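\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\title[A classification theorem for $Q$-polynomial schemes]
{A classification theorem for $Q$-polynomial association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
We classify the $Q$-polynomial association schemes whose spherical
embedding is not nearly orthogonal. There is an absolute constant $c>0$
such that a $Q$-polynomial scheme with $d\ge3$ classes and first
multiplicity $m$ is a Hamming, Johnson, Grassmann or bilinear forms
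scheme whenever two of its points have cosine greater than
$d\,m^{-c/d}$. The exponent is best possible apart from the value of $c$.
In this range we thus prove the conjecture of Bannai and Ito that
$Q$-polynomial schemes are $P$-polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Distance-regular graphs, or $P$-polynomial association schemes, have a
well developed structure theory; see Brouwer--Cohen--Neumaier~\cite{BCN}
and Van Dam--Koolen--Tanaka~\cite{DKT}. Much less is known about their
algebraic duals, the $Q$-polynomial schemes. The excess theorem of
Kurihara~\cite{Kur} recognizes these schemes among spherical $2$-designs,
as the equality case of an inequality. It leaves open which designs
actually occur. The aim of this paper is to determine them when the
design is not nearly orthogonal.

Our model is the following theorem on graphs, due to Sims and
Neumaier~\cite{Neu}.

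\begin{thm}
Fix an integer $\lambda\ge2$. All but finitely many primitive strongly
regular graphs with smallest eigenvalue $-\lambda$ are Latin square graphs
or block graphs of Steiner $2$-designs.
\end{thm}

For larger diameter, results in this direction were obtained by
Metsch~\cite{Met}, Koolen--Bang~\cite{KB} and Lv--Koolen~\cite{LK1,LK2}.
Kivva~\cite{Kiv} characterized Johnson and Hamming graphs among geometric
distance-regular graphs by a small spectral gap together with local
conditions. All of these results start from a distance-regular graph.

A $Q$-polynomial scheme does not come with such a graph.
Bannai--Ito~\cite[p.~312]{BI} conjectured that a primitive scheme with
sufficiently many classes is $Q$-polynomial if and only if it is
$P$-polynomial. Primitivity is needed here, by
Moorhouse--Williford~\cite{MoW}. The general results on $Q$-polynomial
schemes include Suzuki's description of the imprimitive ones~\cite{Suz},
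the theorem of Martin--Williford~\cite{MaW} that each first multiplicity
$m\ge3$ occurs only finitely often, and the log-concavity of the
multiplicities, recently proved by Greaves--Zhu~\cite{GZ}.

A $Q$-polynomial scheme with $d$ classes and first multiplicity $m$ is a
$d$-distance set in the unit sphere of $\R^m$. Let $\tau$ be the largest
inner product of two distinct points. We prove that if $d\ge3$ and
\[
\tau>d\,m^{-c/d},
\]
where $c>0$ is an absolute constant, then the scheme is $P$-polynomial,
and is in fact a Hamming, Johnson, Grassmann or bilinear forms scheme.
We assume neither primitivity nor a group action, and $d$ may grow with
$m$. In particular, for given $d\ge3$ and $\varepsilon>0$, only finitely
many other $Q$-polynomial schemes have $\tau\ge\varepsilon$. The
alternating forms schemes show that the order $1/d$ of the exponent cannot
be improved. For smaller $\tau$ we do not settle the conjecture of Bannai
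and Ito.

Section~\ref{sec:AS} fixes the notation and states the results that we
quote. Section~\ref{sec:pre} contains two new tools: a convexity
inequality for Krein parameters, and a local criterion for the
$P$-polynomial property. The main theorem is stated and proved in
Section~\ref{sec:main}.

\section{Association schemes}\label{sec:AS}

The standard facts in this section can be found in \cite{BI} and
\cite[Chapter~2]{BCN}.

Let $\X=(X,\{R_j\}_{j=0}^d)$ be a symmetric association scheme on $n$
points, with adjacency matrices $A_j$, valencies $k_j$, primitive
idempotents $E_i$ and multiplicities $m_i=\rank E_i$. The
\emph{intersection numbers} and the \emph{Krein parameters} are given by
\[
A_iA_j=\sum_h p^h_{ij}A_h,\qquad
E_i\circ E_j=\frac1n\sum_h q^h_{ij}E_h,
\]
where $\circ$ is the entrywise product. The scheme is
\emph{$P$-polynomial} with respect to the given ordering if the matrix
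$(p^h_{1j})$ is irreducible tridiagonal. It is \emph{$Q$-polynomial} if
$(q^h_{1j})$ is irreducible tridiagonal.

Throughout the paper, $\X$ is $Q$-polynomial with respect to
$E_0,\ldots,E_d$, and $d\ge3$. We put $m=m_1$, $\pi_i=m_i/n$ and
$\rho_i=m_{i-1}/m_i$. The letters $a_i,b_i,c_i$ always denote the
\emph{normalized Krein parameters}
\[
c_i=q^i_{1,i-1}/m,\qquad a_i=q^i_{1i}/m,\qquad b_i=q^i_{1,i+1}/m .
\]
They are nonnegative and satisfy
\[
a_i+b_i+c_i=1,\qquad a_0=c_0=b_d=0,\qquad c_1=1/m,\qquad
c_i=\rho_ib_{i-1}.
\]

The matrix $G=\frac nmE_1=\sum_jt_jA_j$ is the Gram matrix of $n$ unit
vectors which form a spherical $2$-design in $\R^m$. We identify $X$ with
this design, so that $x\cdot y=t_j$ for $(x,y)\in R_j$. The $t_j$ are
distinct. We number the relations so that
\[
1=t_0>t_1>\cdots>t_d,
\]
and we put $\tau=t_1$. Thus $(X,R_1)$ is the nearest neighbor graph.

Define polynomials $u_0=1,u_1,\ldots,u_d$ by
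\begin{equation}\label{eq:rec}
tu_i(t)=c_iu_{i-1}(t)+a_iu_i(t)+b_iu_{i+1}(t).
\end{equation}
For $t\in\{t_0,\ldots,t_d\}$ this also holds when $i=d$. These are the
\emph{predegree polynomials} $q_i$ of \cite{Kur}, rescaled by
$q_i(mt)=m_iu_i(t)$. We have
\begin{equation}\label{eq:eig}
(E_i)_{x,y}=\pi_iu_i(x\cdot y),\qquad A_jE_i=k_ju_i(t_j)E_i .
\end{equation}
In particular $u_i(1)=1$ and $|u_i(t_j)|\le1$. The orthogonality
relations are
\begin{equation}\label{eq:orth}
\sum_jk_ju_i(t_j)u_h(t_j)=\frac{\delta_{ih}}{\pi_i},\qquad
\sum_i\pi_iu_i(t_j)u_i(t_l)=\frac{\delta_{jl}}{k_j}.
\end{equation}

We use two families of probability distributions on $\{0,\ldots,d\}$:
\[
\mu_j(h)=p^j_{1h}/k_1,\qquad w_i(j)=\pi_ik_ju_i(t_j)^2 .
\]
From \eqref{eq:rec}--\eqref{eq:orth} we get
\begin{align}
\sum_h\mu_j(h)u_i(t_h)&=u_i(\tau)u_i(t_j),\label{eq:prod}\\
\sum_jw_i(j)(t_j-a_i)^2&=b_{i-1}c_i+b_ic_{i+1},\label{eq:var}
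\end{align}
where terms with an index out of range are zero.

Let $T$ be the symmetric tridiagonal matrix with $T_{ii}=a_i$ and
$T_{i-1,i}=\sqrt{b_{i-1}c_i}$. Its eigenvalues are the $t_j$, with
eigenvectors $(\sqrt{\pi_i}\,u_i(t_j))_i$. The zeros of $u_i$ are the
eigenvalues of the leading $i\times i$ submatrix of $T$.

A distance-regular graph of diameter $d$ has \emph{classical parameters}
$(d,b,\alpha,\beta)$ if
\[
p^j_{1,j-1}=[j](1+\alpha[j-1]),\qquad
p^j_{1,j+1}=([d]-[j])(\beta-\alpha[j]),
\]
where $[j]=1+b+\cdots+b^{j-1}$. For $d\ge3$ the number $b$ is then an
integer, and $-[d]$ is an eigenvalue
\cite[Proposition~6.2.1, Corollary~8.4.2]{BCN}. We quote three theorems.

\begin{thm}[{Greaves--Zhu~\cite[Theorem~1.1]{GZ}}]\label{thm:GZ}
Every $Q$-polynomial scheme satisfies $\rho_1\le\rho_2\le\cdots\le\rho_d$.
\end{thm}

\begin{thm}[{Terwilliger~\cite[Theorem~4.2]{Ter95}}]\label{thm:Ter}
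Suppose $\X$ is also $P$-polynomial with respect to $A_0,\ldots,A_d$, and
$t_{j-1}-t_j=(t_0-t_1)b^{1-j}$ for $1\le j\le d$, where $b>0$. Then
$(X,R_1)$ has classical parameters $(d,b,\alpha,\beta)$ for some
$\alpha$ and $\beta$.
\end{thm}

The third theorem combines the classification for $b=1$ in
\cite[Theorem~6.1.1]{BCN} with a refinement of Metsch's bound~\cite{Met}.
We state it with a slightly weaker constant.

\begin{thm}[{Lv--Koolen~\cite[Theorem~1]{LK1}}]\label{thm:LK}
Let $\Gamma$ have classical parameters $(d,b,\alpha,\beta)$ with $d\ge3$
and $b\ge1$. Then $\Gamma$ is a Hamming, Johnson, Grassmann or bilinear
forms graph, a Doob graph, a halved cube or the Gosset graph, or else
\[
\beta<2[d]\max\{(b+2)(\alpha b+\alpha+b),\ (b+1)(b^2+b+2)\}.
\]
\end{thm}

\section{Predegree polynomials and Krein parameters}\label{sec:pre}

The lemmas of this section hold for every $Q$-polynomial scheme with
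$d\ge3$. The first is a classical oscillation property.

\begin{lem}[cf.~Gantmacher--Krein~\cite{GK}]\label{lem:minor}
For $1\le h\le d+1$, all $h\times h$ minors of the matrix
$(u_i(t_j))_{0\le i\le d,\,0\le j<h}$ are nonzero and have the same sign.
In particular $u_0(\tau)>u_1(\tau)>\cdots>u_d(\tau)$, and $(X,R_1)$ is
connected.
\end{lem}

\begin{proof}
Let $T$ act as a derivation on $\bigwedge^h\R^{d+1}$. Since $T$ is
irreducible tridiagonal, the matrix of this action in the standard basis
is irreducible and has nonnegative off-diagonal entries. Its largest
eigenvalue is $t_0+\cdots+t_{h-1}$. The coordinates of the corresponding
eigenvector are positive multiples of the minors, so the
Perron--Frobenius theorem gives the first claim. The case $h=2$ gives the
inequalities. By \eqref{eq:eig}, they show that $k_1$ is a simple
eigenvalue of $A_1$.
\end{proof}

Part (ii) of the next lemma is a dual form of Godsil's bound on the
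valency in terms of a multiplicity~\cite{God}.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}[\rm(i)]
\item $1-\tau\ge1/d^2$.
\item Let $j\ge1$. Then $m\le k_j^2+1$, unless $R_0\cup R_j$ is an
equivalence relation, $t_j<0$ and $a_2=0$.
\item If $\tau>0$, then $\tau^d(1-\tau)\le2(d+1)\sqrt{6(a_1+1/m)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The points of $X$ sum to zero, so two of them are at distance more
than $\sqrt2$. They are joined in $(X,R_1)$ by a path with at most $d$
edges, each of length $\sqrt{2-2\tau}$.

(ii) Suppose $u_2(t_j)\ne1$. Choose a polynomial $f$ of degree two with
$f(1)=1$ and $f(t_j)=f(u_2(t_j))=0$. Then $B=f(A_j/k_j)$ agrees with
$E_0$ on the image of $E_0+E_1+E_2$. This image contains all products of
two coordinate functions. Hence, for $x\in X$,
\[
\sum_{y\in X}B_{x,y}\,yy^{\top}=\frac1n\sum_{y\in X}yy^{\top}.
\]
The right side has rank $m$, and the left side has at most $k_j^2+1$
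nonzero terms.

Suppose $u_2(t_j)=1$. Then $t_0$ and $t_j$ are the only solutions of
$u_2(t)=1$. So $R_0\cup R_j$ is the relation of having equal columns in
$E_2$, which is an equivalence relation. The eigenvalues of $A_j/k_j$ are
therefore $1$ and $-1/k_j$. Thus $t_j=-1/k_j\le u_3(t_j)$. Now
\eqref{eq:rec} with $i=2$ gives $t_j\ge(1-a_2)t_j+a_2$, whence $a_2=0$.

(iii) Put $\kappa=a_1+1/m=1-b_1$. By \eqref{eq:rec} we have
$|t_h^2-u_2(t_h)|\le2\kappa$ for all $h$. By \eqref{eq:prod}, under
$\mu_j$ the variable $t_h$ has mean $\tau t_j$ and variance at most
$6\kappa$. So some $t_h$ is within $\sqrt{6\kappa}$ of $\tau t_j$. By
induction, each of the $d+2$ numbers $1,\tau,\ldots,\tau^{d+1}$ is within
$(d+1)\sqrt{6\kappa}$ of some $t_h$. Two of them share the same $h$, and
they differ by at least $\tau^d(1-\tau)$.
\end{proof}

Next we show that the sequence $(a_i)$ is almost convex wherever the
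multiplicities grow quickly. The proof uses raising and flat operators,
as in the theory of the Terwilliger algebra.

\begin{lem}\label{lem:convex}
For $0\le j\le d-2$,
\[
a_j-2a_{j+1}+a_{j+2}\ \ge\ -12\,(a_j+a_{j+1})\sqrt{\rho_{j+2}} .
\]
\end{lem}

\begin{proof}
For $1\le\alpha\le m$, let $M_\alpha$ be the diagonal matrix whose
$(x,x)$-entry is the $\alpha$-th coordinate of $x$. Then
$\sum_\alpha M_\alpha E_iM_\alpha=G\circ E_i$, and so
\begin{equation}\label{eq:contract}
\sum_\alpha E_hM_\alpha E_iM_\alpha E_{h'}
=\delta_{hh'}\frac{q^h_{1i}}{m}E_h .
\end{equation}
In particular $E_iM_\alpha E_h=0$ if $|i-h|>1$. Put
$U_\alpha=\sum_iE_{i+1}M_\alpha E_i$ and
$H_\alpha=\sum_iE_iM_\alpha E_i$. Since the $M_\alpha$ commute,
\begin{equation}\label{eq:comm}
U_\alpha U_\beta=U_\beta U_\alpha,\qquad
H_\alpha U_\beta+U_\alpha H_\beta=H_\beta U_\alpha+U_\beta H_\alpha .
\end{equation}

We consider families of matrices depending on several indices from
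$\{1,\ldots,m\}$, with the inner product $\ip PQ=\sum\tr(P^{\top}Q)$
summed over all the indices. Let $P=E_hP$ be a family which does not
involve $\alpha$. By \eqref{eq:contract},
\[
\|U_\alpha P\|^2=b_h\|P\|^2,\qquad
\|H_\alpha P\|^2=a_h\|P\|^2,\qquad
\|U_\alpha^{\top}P\|^2=c_h\|P\|^2 .
\]
If $P=E_{j+1}PE_h$ and $Q=E_{j+2}QE_h$ do not involve $\alpha$, then the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cross}
|\ip{U_\alpha P}{QH_\alpha}|=|\ip{PH_\alpha}{U_\alpha^{\top}Q}|
\le\sqrt{a_hc_{j+2}}\,\|P\|\,\|Q\| .
\end{equation}

Now take three indices $\alpha_1,\alpha_2,\alpha_3$, and write
$M_s,U_s,H_s$ for $M_{\alpha_s},U_{\alpha_s},H_{\alpha_s}$. Define
\[
\Omega=E_{j+2}M_1M_2M_3E_j,\qquad
V_1=U_2U_3H_1E_j,\qquad Z_1=H_1U_2U_3E_j,
\]
and define $V_2,V_3,Z_2,Z_3$ by permuting the indices. Put
\[
Y=U_1H_2U_3E_j,\qquad Y'=U_2H_1U_3E_j,\qquad N=m_jb_jb_{j+1}.
\]
We have $\Omega=V_3+Y+Z_1$. By \eqref{eq:contract} these three terms are
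mutually orthogonal, with squared norms $Na_j$, $Na_{j+1}$ and
$Na_{j+2}$. Since $\Omega$ is symmetric in the three indices,
\[
\ip\Omega{V_s}=Na_j,\qquad \ip\Omega{Z_s}=Na_{j+2},\qquad
\ip{V_s}{Z_{s'}}=0\quad(s\ne s').
\]
Expanding $\|2\Omega-\sum_sV_s-\sum_sZ_s\|^2\ge0$, we obtain
\begin{equation}\label{eq:gram}
0\le N(-5a_j+4a_{j+1}-5a_{j+2})
+6\bigl(\ip{V_1}{V_2}+\ip{V_1}{Z_1}+\ip{Z_1}{Z_2}\bigr).
\end{equation}

It remains to estimate three inner products. Put
$\epsilon=\sqrt{\rho_{j+2}}=\sqrt{c_{j+2}/b_{j+1}}$. We apply
\eqref{eq:cross} with $\alpha=\alpha_1$, $h=j$ and $Q=U_2U_3E_j$, so that
$QH_1=V_1$. For $P=U_3H_2E_j$ we have $U_1P=V_2$, and we get
\[
\ip{V_1}{V_2}\le N\epsilon a_j .
\]
For $P=E_{j+1}M_2M_3E_j$ we have $U_1P=\Omega-Z_1$ and
$\|P\|^2=m_jb_j(a_j+a_{j+1})$. Hence
\[
\ip{V_1}{Z_1}\le Na_j+N\epsilon(a_j+a_{j+1}).
\]
Finally, $Z_1-Z_2=Y'-Y$ by \eqref{eq:comm}, so
$\ip{Z_1}{Z_2}=N(a_{j+2}-a_{j+1})+\ip Y{Y'}$. We sum over $\alpha_3$
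using $\sum_\alpha U_\alpha E_jU_\alpha^{\top}=c_{j+1}E_{j+1}$, and apply
\eqref{eq:cross} with $h=j+1$. This gives
\[
\ip Y{Y'}=c_{j+1}\ip{U_1H_2E_{j+1}}{U_2E_{j+1}H_1}\le N\epsilon a_{j+1}.
\]
Substituting these estimates in \eqref{eq:gram} proves the lemma.
\end{proof}

The last lemma of this section deduces the $P$-polynomial property from
the first few relations. The cubic in its proof comes from Terwilliger's
tridiagonal relations~\cite{Ter93}. A related criterion in the opposite
direction was given by Juri\v{s}i\'c--Terwilliger--\v{Z}itnik~\cite{JTZ}.

\begin{lem}\label{lem:local}
Suppose that $p^l_{11}=0$ for $l\ge3$, that $p^l_{12}=0$ for $l\ge4$, and
that
\begin{equation}\label{eq:geom}
(t_0-t_1)(t_2-t_3)=(t_1-t_2)^2 .
\end{equation}
Then $\X$ is $P$-polynomial with respect to $A_0,\ldots,A_d$, and
$(X,R_1)$ has classical parameters $(d,b,\alpha,\beta)$ with $b\ge1$.
\end{lem}

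\begin{proof}
Put $b=(t_0-t_1)/(t_1-t_2)>0$ and $f(t)=t_1+(t-t_0)/b$. By
\eqref{eq:geom}, $f(t_j)=t_{j+1}$ for $j=0,1,2$. Define
\[
D_{jl}=k_jp^j_{1l}\,(t_j-t_l)\bigl(t_j-f(t_l)\bigr)\bigl(t_l-f(t_j)\bigr),
\qquad
\widehat D_{ih}=\sum_{j,l}D_{jl}u_i(t_j)u_h(t_l).
\]
Both matrices are skew-symmetric, because $k_jp^j_{1l}=k_lp^l_{1j}$. By
hypothesis $D_{jl}=0$ for $l\le2$. So \eqref{eq:orth} gives
\begin{equation}\label{eq:kill}
\sum_h\widehat D_{ih}\,\pi_hu_h(t_l)=0\qquad(0\le i\le d,\ l=0,1,2).
\end{equation}
By \eqref{eq:prod} and \eqref{eq:orth}, we have
$\sum_{j,l}k_jp^j_{1l}u_i(t_j)u_h(t_l)=0$ for $i\ne h$. The remaining
factor in $D_{jl}$ is a polynomial of total degree three in $t_j$ and
$t_l$. Hence \eqref{eq:rec} shows that $\widehat D_{ih}=0$ for $|i-h|>3$.

Suppose $\widehat D\ne0$, and let $i$ be the index of its first nonzero
row. By skew-symmetry, this row is supported on $\{i+1,i+2,i+3\}$. Then
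\eqref{eq:kill} contradicts Lemma~\ref{lem:minor} with $h=3$. Thus
$\widehat D=0$, and so $D=0$.

Consequently, if $j\ne l$ and $p^j_{1l}\ne0$, then $t_l=f(t_j)$ or
$t_j=f(t_l)$. The iterates $f^s(1)$, $s\in\mathbb Z$, strictly decrease
with $s$, and $f^{-1}(1)>1$. Since $(X,R_1)$ is connected, it follows that
$t_j=f^j(1)$ for all $j$ and that $(p^j_{1l})$ is irreducible
tridiagonal. Theorem~\ref{thm:Ter} now applies, and $b$ is a positive
integer.
\end{proof}

\section{A classification theorem for $Q$-polynomial schemes}
\label{sec:main}

We can now state our main result.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\X$
be a $Q$-polynomial association scheme with $d\ge3$ classes and first
multiplicity $m$. Suppose that the largest inner product $\tau$ of two
distinct points of its spherical embedding satisfies
\[
\tau>d\,m^{-c/d}.
\]
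Then $(X,R_1)$ is a Hamming, Johnson, Grassmann or bilinear forms graph,
and $R_j$ is its distance-$j$ relation for every $j$.
\end{thm}

The proof goes as follows. Convexity separates $\tau$ from the smaller
inner products, and this forces a large jump in the multiplicities. A
clique argument shows that the jump occurs at $m_d$. The valencies then
grow so fast that Lemma~\ref{lem:local} applies.

We argue by contradiction. Suppose that for each positive integer $\nu$
there is a counterexample with $c=1/\nu$. Until the end of the proof we
consider this sequence of schemes as $\nu\to\infty$, and we discard
finitely many terms or pass to a subsequence when needed. The number $d$
may vary along the sequence. We have $\tau>0$ and
$(d/\tau)^d<m^{1/\nu}$, so $m\to\infty$. Put
\[
\delta=\frac{\tau}{4d^2}.
\]
Then $\delta^{-d}\le(d/\tau)^{4d}=m^{o(1)}$.

We call a quantity \emph{small} if its absolute value is at most
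$m^{-\varepsilon}$ for some fixed $\varepsilon>0$ and all large $\nu$. We
write $x\approx y$ if $x-y$ is small. For positive quantities we write
$x\lesssim y$ if $x\le m^{o(1)}y$. All such estimates are uniform in the
indices and points involved. Note that $d$ and $\delta^{-d}$ are
$\lesssim1$, and that a small quantity remains small when it is multiplied
by a quantity which is $\lesssim1$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:start}
1-\tau\ge4\delta,\qquad k_1\ge\sqrt{m-1},\qquad a_1\gtrsim1 .
\end{equation}

Let $r$ be the largest index with $\rho_r\le\delta^4$. It exists because
$\rho_1=1/m$. We put
\[
e=r-1,\qquad\gamma=u_e(\tau),\qquad
C=\{j\ge1\mid t_j\ge\tau-8\delta\}.
\]

\begin{lem}\label{lem:head}
The following hold.
\begin{enumerate}[\rm(i)]
\item For $i\le e$, the zeros of $u_i$ lie in $[-1,\tau-9\delta]$, and
$1\lesssim|u_i(t)|\lesssim1$ on the complex disc $|t-\tau|\le8\delta$. In
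particular $\gamma\gtrsim1$.
\item $\pi_r\gtrsim1$, and $\rho_i\approx c_i\approx0$ for $1\le i\le r$.
\item $a_e\approx\tau$ and $e\ge1$.
\item If $j\in C$, then $t_j\approx\tau$ and $u_e(t_j)\approx\gamma$. If
$j\notin C\cup\{0\}$, then $u_e(t_j)\approx0$. Moreover
$w_e(C)\approx1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Theorem~\ref{thm:GZ}, $c_i\le\rho_i\le\delta^4$ for $i\le r$.
Replace the entries $T_{i-1,i}$ and $T_{i,i-1}$ with $i\le r$ by zero.
This moves each eigenvalue by at most $2\delta^2$. The new matrix has the
eigenvalue $a_e$. Its block on $\{r,\ldots,d\}$ is similar to a
nonnegative matrix with row sums at least $1-\delta^4$, so this block has
an eigenvalue at least $1-\delta^4>\tau+2\delta^2$. Since $\tau$ is the
second largest eigenvalue of $T$, we get $a_e\le\tau+2\delta^2$.

By Lemma~\ref{lem:convex}, the sequence $a_l+12\delta^2l^2$ is convex for
$0\le l\le e$. Since $a_0=0$ and $\tau/d\ge12\delta$, we obtain
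\[
a_l\le\frac le\,a_e+3d^2\delta^2\le\tau-10\delta\qquad(0\le l<e).
\]
The zeros $z$ of $u_i$ are within $2\delta^2$ of $a_0,\ldots,a_{i-1}$, so
they lie in the stated interval. From $u_i(t)=\prod_z(t-z)/(1-z)$ we get
$(\delta/2)^d\le|u_i(t)|\le\delta^{-d}$ on the disc, and $\gamma>0$.

(ii) We have $\rho_i>\delta^4$ for $i>r$. Hence
$\pi_i\le\delta^{-4d}\pi_r$ for all $i$, and $\pi_r\gtrsim1$. Since
$\pi_ek_1\gamma^2=w_e(1)\le1$, the number $\pi_e$ is small by
\eqref{eq:start}. So $\rho_r=\pi_e/\pi_r$ is small, and
$c_i\le\rho_i\le\rho_r$ for $i\le r$.

(iii) Suppose $k_j\ge\sqrt{m-1}$. Then $w_r(j)\le1$ gives
$u_r(t_j)\approx0$, and \eqref{eq:rec} gives
\begin{equation}\label{eq:dich}
(t_j-a_e)\,u_e(t_j)\approx0 .
\end{equation}
For $j=1$ this shows $a_e\approx\tau$. As $a_0=0$ and $\tau\gtrsim1$, we
have $e\ge1$.

(iv) Now $\rho_2$ is small, so $a_2>0$ by Lemma~\ref{lem:convex} and
\eqref{eq:start}. By Lemma~\ref{lem:basic}(ii), the relation
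\eqref{eq:dich} holds for all $j\ge1$. Together with (i), it gives the
first two claims. By \eqref{eq:var}, $\sum_jw_e(j)(t_j-\tau)^2$ is small.
Since $|t_j-\tau|\ge4\delta$ for $j\notin C$, the last claim follows.
\end{proof}

The next lemma turns approximate information on an idempotent into an
exact integral matrix. It adapts the claw and clique argument of
Bose~\cite{Bos} and Bose--Laskar~\cite{BL}; see also \cite{Met}. We shall
apply it to $E_e$ and to $E_1$.

\begin{lem}\label{lem:clique}
Let $i$ be an index, let $\xi\gtrsim1$, and let
$D_0\subseteq D\subseteq\{1,\ldots,d\}$. Suppose that
$w_i(D_0)\approx1$ and
\[
u_i(t_j)\approx\xi\ \ (j\in D_0),\qquad
u_i(t_j)\ge\xi\ \ (j\in D\setminus D_0),\qquad
u_i(t_j)\approx0\ \ (j\notin D\cup\{0\}).
\]
Let $\Gamma$ be the graph $(X,\bigcup_{j\in D}R_j)$, and let $W$ be its
valency. Then:
\begin{enumerate}[\rm(i)]
\item $\pi_iW\xi^2\approx1$.
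\item There are a family $\mathcal L$ of cliques of $\Gamma$ and integers
$\varphi_j\approx u_i(t_j)/\xi$ such that each pair in $R_j$ lies in
exactly $\varphi_j$ members of $\mathcal L$, for $0\le j\le d$.
\item The matrix $F=\sum_j\varphi_jA_j$ is positive semidefinite, and
$FE_i\ne0$. If $h\ne i$ and $m_h\gtrsim m_i$, then $FE_h=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Call an edge \emph{typical} if it lies in some $R_j$ with $j\in D_0$.
Let $W_0$ be the number of typical edges at a vertex. From
$w_i(D_0)\approx1$ we get $\pi_iW_0\xi^2\approx1$. The rest of $w_i$ has
small mass, so $\pi_i$ and $\pi_i(W-W_0)\xi^2$ are small. This proves
(i), and shows that $1/W$ and $(W-W_0)/W$ are small.

(ii) Let $(x,y)\in R_h$. By \eqref{eq:eig},
\[
\sum_{z\in\Gamma(x)}u_i(y\cdot z)=u_i(t_h)\sum_{j\in D}k_ju_i(t_j).
\]
Dividing by $\xi W$, we obtain
\begin{equation}\label{eq:common}
|\Gamma(x)\cap\Gamma(y)|/W\approx u_i(t_h).
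\end{equation}
So there is a small $\eta\ge1/W$ with the following properties. Distinct
nonadjacent vertices have at most $\eta W$ common neighbors. Adjacent
vertices have at least $(\xi-\eta)W$ common neighbors, and at most
$(\xi+\eta)W$ if the edge is typical. Finally, $W_0\ge(1-\eta)W$.

Fix $x\in X$. If $\Gamma(x)$ contains $s$ pairwise nonadjacent vertices,
then inclusion--exclusion gives $s(\xi-\eta)-\binom s2\eta\le1$. This
fails for $s=\lceil2/\xi\rceil$. Hence $s\lesssim1$, and $s\xi$ exceeds
$1$ by at most a small amount. Choose a maximal set $y_1,\ldots,y_K$ of
pairwise nonadjacent vertices joined to $x$ by typical edges. By
maximality, $1-\eta\le K(\xi+2\eta)$. It follows that $K\approx1/\xi$,
and that $\Gamma(x)$ does not contain $K+1$ pairwise nonadjacent
vertices.

For $1\le s\le K$, consider the vertices of $\Gamma(x)$ which are neither
equal nor adjacent to any $y_{s'}$ with $s'\ne s$. By the last
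observation they form a clique. Extend this clique, together with $x$, to
a maximal clique $L_s$. It contains $y_s$, and
\[
(\xi-K\eta)W\le|L_s|\le(\xi+\eta)W+2 .
\]

Let $\mathcal L$ be the family of all maximal cliques with at least
$\xi W/2$ vertices. A vertex outside $L\in\mathcal L$ is nonadjacent to
some vertex of $L$, so it has at most $\eta W$ neighbors in $L$. In
particular, two members of $\mathcal L$ share at most $\eta W$ vertices.
Thus the distinct cliques $L_1,\ldots,L_K$ cover all but a small
proportion of $\Gamma(x)$, and there is no room for a further member of
$\mathcal L$ through $x$.

If $y$ lies in exactly $\varphi$ of $L_1,\ldots,L_K$, then
$|\Gamma(x)\cap\Gamma(y)|/W\approx\varphi\xi$. By \eqref{eq:common},
$\varphi\approx u_i(t_h)/\xi$. Being an integer, $\varphi$ depends only
on $h$.

(iii) We have $F=BB^{\top}$, where $B$ is the incidence matrix of $X$ and
$\mathcal L$. Every point lies in $K$ members of $\mathcal L$, and every
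member $L$ satisfies $|L|/W\approx\xi$. By (i),
\[
\frac{\rank F}{m_i}\le\frac{|\mathcal L|}{n\pi_i}
\approx\frac{K}{\pi_iW\xi}\approx1 .
\]
The eigenvalue of $F$ on $E_i$ is $\sum_j\varphi_jk_ju_i(t_j)$. It is
positive, because $\varphi_j=0$ for $j\notin D\cup\{0\}$. So if $h\ne i$
and $FE_h\ne0$, then $m_h/m_i$ is small.
\end{proof}

By Lemma~\ref{lem:head}, we may apply Lemma~\ref{lem:clique} with $i=e$,
$\xi=\gamma$ and $D_0=D=C$. From now on, $W$ and $K=\varphi_0$ refer to
this application. Then $K\approx1/\gamma$ and
$F=KI+\sum_{j\in C}A_j$. Let
\[
g_i=\sum_{j\in C}k_ju_i(t_j)
\]
be the eigenvalue of $\sum_{j\in C}A_j$ on $E_i$. We have
$\pi_eg_e\approx K$, and
\begin{equation}\label{eq:g}
g_i\ge-K\ \text{ for all }i,\qquad
g_i=-K\ \text{ if }i\ne e\text{ and }m_i\gtrsim m_e .
\end{equation}
In particular $g_r=-K$. We use this to show that $m_d$, which is the
excess in the sense of \cite{Kur}, accounts for almost all of $n$.

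\begin{lem}\label{lem:tail}
We have $r=d$ and $\pi_d\approx1$.
\end{lem}

\begin{proof}
Put
\[
S_i(t)=\sum_j\frac{k_ju_i(t_j)}{t-t_j}.
\]
We write $\oint$ for the integral over the circle $|t-\tau|=\delta$,
divided by $2\pi\sqrt{-1}$. All estimates for functions of $t$ are made
on this circle. Every $t_j$ is at distance at least $\delta/2$ from the
circle, and lies inside it exactly when $j\in C$. So $g_i=\oint S_i$.

\emph{Step 1: $\pi_r\approx1$.} Write $p=\pi_r=w_r(0)$ and $y=w_r(C)$,
and let $\sum'$ denote summation over $j\notin C\cup\{0\}$. The quotient
$(u_r(t)-u_r(t_j))/(t-t_j)$ is a polynomial in $t_j$ of degree less than
$r$. So \eqref{eq:orth} gives
\[
p\,u_r(t)S_r(t)=\sum_j\frac{w_r(j)}{t-t_j}.
\]
By \eqref{eq:rec} and Lemma~\ref{lem:head}, we have $b_e\approx1-\tau$
and $u_r(t)\approx(t-\tau)u_e(t)/(1-\tau)$. Hence
\begin{equation}\label{eq:Sr}
S_r(t)\approx\frac{1-\tau}{p\,(t-\tau)u_e(t)}
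\left(\frac p{t-1}+\frac y{t-\tau}
+{\sum}'\frac{w_r(j)}{t-t_j}\right).
\end{equation}
The only pole of the right side inside the circle is $\tau$. Put
$\sigma=u_e'(\tau)/u_e(\tau)$. This is the sum of $1/(\tau-z)$ over the
$e\ge1$ zeros $z$ of $u_e$, so $\frac12\le\sigma\lesssim1$. Integrating
\eqref{eq:Sr}, we get
\[
g_r\approx-K+\frac{(1-\tau)K}{p}
\left({\sum}'\frac{w_r(j)}{\tau-t_j}-\sigma y\right).
\]
Since $g_r=-K$, it follows that
\begin{equation}\label{eq:y}
\sigma y\approx{\sum}'\frac{w_r(j)}{\tau-t_j}\le\frac{1-p-y}{\delta}.
\end{equation}

Next, \eqref{eq:Sr} gives $\oint(t-\tau)S_r\approx(1-\tau)Ky/p$. On the
other hand, by \eqref{eq:rec} and \eqref{eq:g},
\begin{align*}
\oint(t-\tau)S_r&=c_rg_e+(a_r-\tau)g_r+b_rg_{r+1}\\
&\ge\frac{b_e\pi_eg_e}{p}-K(1-c_r-\tau)
\approx\frac{(1-\tau)K(1-p)}{p}.
\end{align*}
So the nonnegative number $1-p-y$ is small. By \eqref{eq:y}, $y$ is
small too. Thus $p\approx1$, and \eqref{eq:Sr} becomes
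\begin{equation}\label{eq:Sr2}
S_r(t)\approx-\frac{1-\tau}{(1-t)(t-\tau)u_e(t)} .
\end{equation}

\emph{Step 2: $r=d$.} Suppose $r<d$. By Step~1 and
Theorem~\ref{thm:GZ}, the numbers
$b_i\le\pi_{i+1}/\pi_i\le\pi_{r+1}/\pi_r$ are small for $r\le i<d$. Thus
the right side of \eqref{eq:var} is small for every $i$. Each $a_i$ is
therefore within a small distance of some $t_j$, and
$|t-a_i|\ge\delta/4$ on the circle. By \eqref{eq:rec} and
\eqref{eq:orth},
\[
(t-a_i)S_i=c_iS_{i-1}+b_iS_{i+1}\qquad(1\le i\le d).
\]
Downward induction from $i=d$ gives $|S_i|\le(8/\delta)|S_{i-1}|$ for
$i>r$. Writing $a=a_{r+1}$, we conclude that
\begin{equation}\label{eq:Sr3}
S_{r+1}(t)\approx\frac{1-a}{t-a}\,S_r(t).
\end{equation}
Since $w_{r+1}(0)=\pi_{r+1}$ is small, there is $j\ge1$ with
$w_{r+1}(j)\ge1/(2d)$. By \eqref{eq:var}, $a\approx t_j$.

If $j\notin C$, then $0\le a\le\tau-7\delta$. Integrating
\eqref{eq:Sr3} with the help of \eqref{eq:Sr2}, we get
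\[
g_{r+1}\approx-K\,\frac{1-a}{\tau-a}\le-K-K(1-\tau).
\]
This contradicts \eqref{eq:g}.

If $j\in C$, then $a\approx\tau$, and the same integration gives
\[
g_{r+1}\approx-(1-\tau)^2\,
\frac{\mathrm d}{\mathrm dt}\,\frac1{(1-t)u_e(t)}\bigg|_{t=\tau}
\approx-K+K(1-\tau)\sigma .
\]
So $g_{r+1}\ne-K$. But $1/(2d)\le w_{r+1}(j)\le\pi_{r+1}W$, and
$\pi_eW\lesssim1$ by Lemma~\ref{lem:clique}(i). Hence
$m_{r+1}\gtrsim m_e$, which again contradicts \eqref{eq:g}.
\end{proof}

\begin{lem}\label{lem:final}
The hypotheses of Lemma~\ref{lem:local} hold, and $C=\{1\}$.
\end{lem}

\begin{proof}
Put $\rho=\rho_d$. By Lemmas \ref{lem:head} and \ref{lem:tail}, $\rho$ is
small and $c_i\le\rho_i\le\rho$ for all $i$. By Lemma~\ref{lem:convex},
the sequence $a_i+12\sqrt\rho\,i^2$ is convex for $0\le i\le d$. Since
$a_0=0$ and $a_1\gtrsim1$, all differences $a_{i+1}-a_i$ are positive and
$\gtrsim1$. The off-diagonal entries of $T$ are small. Together with
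\eqref{eq:var}, this gives
\begin{equation}\label{eq:loc}
t_j\approx a_{d-j},\qquad
w_{d-j}(j)=\pi_{d-j}k_ju_{d-j}(t_j)^2\approx1\qquad(0\le j\le d).
\end{equation}
In particular $C=\{1\}$, $t_2\gtrsim1$, and $k_j\ge1/(2\pi_{d-j})$. Since
$w_i(j)\le1$, it also follows that
\begin{equation}\label{eq:zero}
u_i(t_j)\approx0\qquad(i>d-j).
\end{equation}

We now bound $k_1$ and $k_2$ from above. As
$u_{d-1}(\tau)=\gamma\gtrsim1$, we have
$k_1\lesssim1/\pi_{d-1}\lesssim1/\rho$. The number $\mu_1(0)=1/k_1$ is
small. So \eqref{eq:prod} with $i=d-1$ and \eqref{eq:zero} give
$\mu_1(1)\approx\gamma$. By Lemma~\ref{lem:minor} and \eqref{eq:rec}, we
have $\gamma\le u_2(\tau)\le\tau^2$. Now \eqref{eq:prod} with $i=1$ gives
\[
\tau^2\le\mu_1(0)+\mu_1(1)\tau+t_2 .
\]
Hence, up to a small error, $t_2\ge\tau^2(1-\tau)\ge16d^2\delta^2$. By
convexity, and again up to a small error, $a_l\le(1-1/d)t_2$ for
$l<d-2$. Every zero of $u_{d-2}$ is therefore at most $t_2-\delta^2$. So
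$u_{d-2}(t_2)\ge(\delta^2/2)^d\gtrsim1$, and $k_2\lesssim1/\pi_{d-2}$.

Since $\rho$ is small, we obtain
\[
k_l\ge\frac1{2\rho^3}>k_1^2\quad(l\ge3),\qquad
k_l\ge\frac1{2\rho^2\pi_{d-2}}>k_1k_2\quad(l\ge4).
\]
The intersection numbers are nonnegative integers, and
$\sum_lp^l_{1j}k_l=k_1k_j$. Therefore $p^l_{11}=0$ for $l\ge3$, and
$p^l_{12}=0$ for $l\ge4$.

It remains to prove \eqref{eq:geom}, and we first prove it approximately.
We now know that $\mu_1$ is supported on $\{0,1,2\}$ and $\mu_2$ on
$\{1,2,3\}$. Put $\gamma'=u_{d-2}(\tau)$. Using \eqref{eq:prod} with
$i=d-1$ and $i=d-2$, together with \eqref{eq:zero}, we find
$\mu_2(1)\approx0$ and $\mu_2(2)\approx\gamma'$. So \eqref{eq:prod} with
$i=1$ gives
\[
\gamma(\tau-t_2)\approx\tau^2-t_2,\qquad
(1-\gamma')(t_2-t_3)\approx t_2(1-\tau).
\]
By \eqref{eq:rec} with $i=d-2$, we have
$\gamma'(\tau-t_2)\approx\gamma(1-t_2)$. Hence
\[
(1-\gamma')(\tau-t_2)^2\approx(\tau-t_2)^2-(1-t_2)(\tau^2-t_2)
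=t_2(1-\tau)^2 .
\]
Eliminating $1-\gamma'$ and dividing by $t_2(1-\tau)\gtrsim1$, we get
\begin{equation}\label{eq:approxgeom}
(t_0-t_1)(t_2-t_3)\approx(t_1-t_2)^2 .
\end{equation}

By \eqref{eq:loc}, we have $t_d\approx0$, $t_{d-1}\gtrsim1$ and
$w_1(d-1)\approx1$. So Lemma~\ref{lem:clique} applies with $i=1$,
$\xi=t_{d-1}$, $D_0=\{d-1\}$ and $D=\{1,\ldots,d-1\}$. It gives integers
$\varphi_j\approx t_j/t_{d-1}$. Since $m_h\ge m_1$ for $h\ge2$, the matrix
$\sum_j\varphi_jA_j$ is a linear combination of $E_0$ and $E_1$, in which
$E_1$ occurs. Thus $\varphi_j=\lambda+\lambda't_j$ exactly, for some
$\lambda$ and some $\lambda'\ne0$. By \eqref{eq:approxgeom}, the integer
\[
(\varphi_0-\varphi_1)(\varphi_2-\varphi_3)-(\varphi_1-\varphi_2)^2
\]
is small, so it is zero. This proves \eqref{eq:geom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas \ref{lem:final} and \ref{lem:local}, the graph
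$\Gamma=(X,R_1)$ is distance-regular with distance relations
$R_0,\ldots,R_d$, and it has classical parameters $(d,b,\alpha,\beta)$
with $b\ge1$. Since $C=\{1\}$, the matrix $A_1+KI$ is positive
semidefinite. Hence $b\le[d]\le K$. In the family $\mathcal L$ from the
first application of Lemma~\ref{lem:clique}, each vertex lies in $K$
cliques and each edge in exactly one. So two nonadjacent vertices have at
most $K^2$ common neighbors, that is, $(b+1)(\alpha+1)\le K^2$.

Recall that $K\lesssim1$. If the inequality in Theorem~\ref{thm:LK}
holds, then $k_1=\beta[d]\lesssim1$. If $\Gamma$ is a Doob graph, a halved
cube or the Gosset graph, then $k_1\le3d^2\lesssim1$. Both cases
contradict $k_1\ge\sqrt{m-1}$. So for large $\nu$ the graph $\Gamma$ is a
Hamming, Johnson, Grassmann or bilinear forms graph. This contradicts the
choice of the sequence.
\end{proof}

\begin{cor}
Let $d\ge3$ and $\varepsilon>0$. Apart from Hamming, Johnson, Grassmann
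and bilinear forms schemes, there are only finitely many $Q$-polynomial
schemes with $d$ classes and $\tau\ge\varepsilon$.
\end{cor}

\begin{proof}
For any other such scheme, Theorem~\ref{thm:main} gives
$m\le(d/\varepsilon)^{d/c}$. Every function on $X$ is the restriction of
a polynomial of degree at most $d$, so $n\le\binom{m+d}{d}$.
\end{proof}

Finally we return to the excess theorem. Let $X$ be a spherical
$2$-design in $\R^m$ with $s$ distances. Let $F_s$ be the orthogonal
projection onto the functions on $X$ which are orthogonal to all
polynomials of degree less than $s$, and suppose $F_s\ne0$. Let $q_s$ be
the predegree polynomial of $X$ of degree $s$. Then
\cite[Theorem~4.1]{Kur} states that $\tr F_s\le q_s(m)$, with equality
exactly when $X$ is the embedding of a $Q$-polynomial scheme.

\begin{cor}
In this situation, suppose that $s\ge3$ and that two distinct points of
$X$ make an angle with cosine greater than $s\,m^{-c/s}$. Then
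$\tr F_s=q_s(m)$ if and only if $X$ is, up to scaling, the embedding of a
Hamming, Johnson, Grassmann or bilinear forms graph in the eigenspace of
its second largest eigenvalue.
\end{cor}

\begin{proof}
These graphs are $Q$-polynomial with respect to that eigenvalue
\cite[Corollary~8.4.2]{BCN}. Conversely, if equality holds, then
Theorem~\ref{thm:main} applies. By Lemma~\ref{lem:minor}, $E_1$ belongs to
the second largest eigenvalue of $A_1$.
\end{proof}

\begin{rem}
The alternating forms graph on $\mathbb F_q^{2d}$ is formally self-dual
and has classical parameters $(d,q^2,q^2-1,q^{2d-1}-1)$
\cite[Section~9.5]{BCN}. For fixed $d$ and $q\to\infty$, it has
$m\sim q^{4d-3}$ and $\tau\sim q^{-2}\sim m^{-2/(4d-3)}$. So the exponent
in Theorem~\ref{thm:main} has the right order in $d$, and any admissible
constant satisfies $c\le1/2$. We have not computed a value of $c$.
\end{rem}

\begin{rem}
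Suppose $\X$ is primitive and is not one of the four families. Then the
negative inner products are bounded as well. Indeed, \eqref{eq:eig} gives
$t_j^2=\sum_hp^j_{jh}t_h/k_j$. So Theorem~\ref{thm:main} and
Lemma~\ref{lem:basic}(ii) yield
\[
t_j^2\le d\,m^{-c/d}+(m-1)^{-1/2}\qquad(1\le j\le d).
\]
In particular, this bound holds for every primitive $Q$-polynomial scheme
which is not $P$-polynomial.
\end{rem}

\end{document}
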